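\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\Mass}{\mathbf M}
\newcommand{\Flat}{\mathbf F}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title[A rectified flow and Brakke's motion]{A rectified $k$-harmonic map flow and Brakke's motion by mean curvature in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a parabolic system which approximates the mean curvature flow of any given codimension $k\geq 2$ for all time, including after singularities. The system is a rectified $k$-harmonic map flow from a closed Riemannian manifold into $S^k$, with a potential and a perturbation that decays in time. We show that its solutions are globally smooth and that, under an energy bound alone, their energy measures subconverge to a rectifiable Brakke flow with a universal lower density bound. As an application, we start the limit flow from any integral cycle dual to a given homotopy class, and identify it with the classical flow as long as the latter exists. We also show that for $k\geq 3$ the corresponding convergence theorem is false for the usual Ginzburg-Landau functional.
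\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, let $k<n$ be a positive integer, and set $m=n-k$. A family $\{\mu_t\}_{t\geq0}$ of Radon measures on $M$ is called a \emph{Brakke flow of codimension $k$} (see \cite{Br}) if it has two properties. For a.e.\ $t$, the measure $\mu_t=\theta_t\HH^m\llcorner\Gamma_t$ is a rectifiable $m$-varifold with a generalized mean curvature $H\in L^2(d\mu_t\,dt)$ normal to $\Gamma_t$. Moreover,
\begin{equation}\label{Brakke}
\int_M\phi\,d\mu_{t}\,\Big|_{t=t_1}^{t=t_2}\leq\int_{t_1}^{t_2}\!\!\int_M\left(\partial_t\phi+\nabla\phi\cdot H-\phi|H|^2\right)d\mu_t\,dt
\end{equation}
for all $0\leq t_1<t_2$ and all nonnegative $\phi\in C^1(M\times[0,\infty))$. A basic problem is to obtain such flows as singular limits of a parabolic system whose solutions stay smooth for all time.

When $k=1$, Ilmanen \cite{I1} solved this problem with the Allen-Cahn equation, and Tonegawa \cite{To} showed that the limit has integer multiplicity (see \cite{LT} for a recent multiphase result). When $k=2$, Ambrosio and Soner \cite{AS} obtained a Brakke flow from the Ginzburg-Landau equation under the hypothesis of a lower density bound. Bethuel, Orlandi and Smets \cite{BOS} removed the hypothesis: for all data with the natural energy bound, the limit of the energy is the sum of an absolutely continuous measure and a Brakke flow. Parise, Pigati and Stern \cite{PPS1} obtained integral Brakke flows of codimension two from the $U(1)$-Higgs flow. Related results for the defect measure of the harmonic map flow are due to Lin and Wang \cite{LW}.

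When $k\geq3$, much less is known. Jerrard and Soner \cite{JS} studied a quasilinear flow associated with the functional
\begin{equation}\label{GL}
I_\eps(u)=\int_M\Big(|\nabla u|^2+\frac{(1-|u|^2)^2}{2\eps^2}\Big)^{k/2}dv,\qquad u:M\to\R^k,
\end{equation}
in Euclidean space, and showed that for suitable data the energy concentrates on a given \emph{smooth} mean curvature flow of codimension $k$. For $k=3$, Parise, Pigati and Stern \cite{PPS2} proved $\Gamma$-convergence of the $SU(2)$ Yang-Mills-Higgs energy to the area, and raised the question of convergence of the gradient flows. As far as we know, the literature contains no parabolic system which is shown to converge to a Brakke flow in arbitrary codimension. The purpose of this paper is to provide one.

Our starting point is the rectified $n$-harmonic map flow of Hong \cite{Ho}. His idea is to put the coefficient of the degenerate elliptic operator in front of $\partial_tu$ as well, so that the flow has the scaling of the heat equation. (The same weight is implicit in the system of \cite{JS}.) In order to stay in a homotopy class, he also adds a small multiple of $|\nabla u|^{n+1}$ to the energy. We apply both devices to the $k$-energy with $k<n$, whose concentration sets have codimension $k$, and we let the coefficient of the perturbation decay in time.

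From now on $2\leq k<n$ and $q=n+1$. Fix a point $p\in S^k\subset\R^{k+1}$. For $\eps\in(0,1)$ and $u:M\times[0,\infty)\to S^k$ we set
\begin{gather*}
e=\eps^2+|\nabla u|^2+\frac{|u-p|^2}{\eps^2},\qquad h(t)=\frac1\eps\exp\Big(\frac t\eps\Big),\qquad\delta(t)=\exp(-h(t)),\\
F=\frac1ke^{k/2}+\frac{\delta(t)}qe^{q/2},\qquad a=2\frac{\partial F}{\partial e}=e^{k/2-1}+\delta(t)e^{q/2-1}.
\end{gather*}
The rectified gradient flow of $\int_MF\,dv$ is
\begin{equation}\label{flow}
a\,\partial_tu=\dv(a\nabla u)+a|\nabla u|^2u+\frac a{\eps^2}\big(p-(p\cdot u)u\big).
\end{equation}
After division by $a$, this is a uniformly parabolic system of second order. Our first result is:

\begin{thm}\label{T1}
For every $\eps\in(0,1)$ and every $u_0\in C^\infty(M,S^k)$, the flow \eqref{flow} has a unique smooth solution $u:M\times[0,\infty)\to S^k$ with $u(0)=u_0$.
\end{thm}

For a solution $u^\eps$ we write $\mu^\eps_t=F(\cdot,t)\,dv$. Our main result is a theorem of Bethuel-Orlandi-Smets type in every codimension:

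\begin{thm}\label{T2}
Let $u^\eps$ be smooth solutions of \eqref{flow} with $\mu^\eps_0(M)\leq\Lambda$, for a sequence $\eps\to0$. Along a subsequence, $\mu^\eps_t\rightharpoonup\mu_t$ for every $t\geq0$, and $\{\mu_t\}_{t\geq0}$ is a Brakke flow of codimension $k$. For a.e.\ $t$ its density satisfies $\theta_t\geq\theta_*$ $\mu_t$-a.e., where $\theta_*>0$ depends only on $n$ and $k$. Moreover, $\HH^m(\spt\mu_t)<\infty$ for every $t>0$.
\end{thm}

The weight $a$ is what produces a monotonicity formula and the sharp constant in \eqref{Brakke}. The main difficulty is that the perturbation enters the monotonicity formula with the wrong sign. The decay of $\delta$ compensates for this at scales above $\eps$. At smaller scales we use that the flow forces $\iint\delta|\log\delta|e^{q/2}\to0$. This is a dynamical version of the entropy condition which, in min-max theory, is obtained from Struwe's monotonicity trick (see Rivi\`ere \cite{Ri}). It gives monotonicity only outside a set of small energy. We therefore replace the usual small-energy regularity theorem by an integral estimate which tolerates an exceptional set (Lemma \ref{key}).

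A Brakke flow is allowed to vanish suddenly, so we next show that our limit carries the topology of the maps, in the spirit of the enhanced motions of Ilmanen \cite{I2}. Let $M$ be oriented and let $\omega$ be the volume form of $S^k$, normalized to have integral one. We define $m$-currents and a constant by
\[J^\eps_t(\alpha)=\int_Mu^\eps(t)^*\omega\wedge\alpha,\qquad\kappa=k^{k/2-1}\HH^k(S^k).\]
For a current $T$ we write $\|T\|$ for its mass measure, $\Mass(T)$ for its mass, and $\Flat(T)=\sup\{T(\alpha):|\alpha|\leq1,\ |d\alpha|\leq1\}$ for its flat norm.

\begin{thm}\label{T3}
Let $M$ be oriented.

{\rm(i)} In Theorem \ref{T2}, along a further subsequence, $J^\eps_t$ converges weakly for every $t\geq0$ to an integral cycle $J_t$, and
\[\kappa\|J_t\|\leq\mu_t,\qquad\Flat(J_t-J_s)\leq C\Lambda|t-s|^{1/2}.\]

{\rm(ii)} Let $f\in C^\infty(M,S^k)$ and let $T$ be an integral $m$-cycle which is Poincar\'e dual to $f^*[S^k]\in H^k(M;\mathbb Z)$; for example, $f$ is constant and $T$ is any integral boundary. Then there are smooth initial values $u_0^\eps$ homotopic to $f$ with $J_0^\eps\rightharpoonup T$ and $\mu_0^\eps\rightharpoonup\kappa\|T\|$ as $\eps\to0$.

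{\rm(iii)} Let $\{\Sigma_t\}_{0\leq t<t_*}$ be a smooth mean curvature flow of closed oriented embedded $m$-dimensional submanifolds. If $J_0=[\Sigma_0]$ and $\mu_0=\kappa\HH^m\llcorner\Sigma_0$, then $J_t=[\Sigma_t]$ and $\mu_t=\kappa\HH^m\llcorner\Sigma_t$ for all $t<t_*$.
\end{thm}

No assumption is made on the normal bundle of $\Sigma_0$.

Finally, one may ask whether the theorem of \cite{BOS} extends to the functional \eqref{GL} itself, whose natural energy scale is $|\log\eps|$. The answer is negative, already for static solutions:

\begin{thm}\label{T4}
Let $3\leq k<n$ and $M=(\R/2\pi\mathbb Z)^n$. There are critical points $u_\eps$ of $I_\eps$ with $I_\eps(u_\eps)\leq C|\log\eps|$ whose energy measures, divided by $|\log\eps|$, converge along a sequence $\eps\to0$ to
\[c_0\HH^{n-1}\llcorner\{x_1=0\}+c_1\HH^{n-1}\llcorner\{x_1=\pi\},\qquad c_0,c_1>0.\]
This measure is not the sum of an absolutely continuous measure and an $m$-rectifiable measure.
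\end{thm}

\begin{rem}
As in \cite{BOS}, the limit varifolds in Theorem \ref{T2} are rectifiable, and we do not claim that $\theta_t/\kappa$ is an integer after singularities. We do not know whether Theorem \ref{T2} holds with a coefficient $\delta$ independent of time.
\end{rem}

Section 2 contains the basic identities and the proof of Theorem \ref{T1}. In Section 3 we derive the monotonicity formula and the main integral estimate. Theorems \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections 4, 5 and 6 respectively.

\section{Basic identities and global existence}

We write
\[\sigma=\frac\delta qe^{q/2},\qquad\gamma_{ij}=\nabla_iu\cdot\nabla_ju,\qquad S=Fg-a\gamma.\]
Since $q-k=m+1$, we have
\begin{equation}\label{alg}
a|\nabla u|^2\leq ae=kF+(m+1)\sigma\leq qF,\qquad S\leq Fg,\qquad\tr S\geq mF-(m+1)\sigma.
\end{equation}

\begin{lem}\label{identities}
Let $u$ be a smooth solution of \eqref{flow}. For every $C^1$ function $\phi(x,t)$ and every $C^1$ vector field $X$,
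\begin{align}
\frac d{dt}\int_M\phi F\,dv&=\int_M\left(F\partial_t\phi-\phi\,(a|\partial_tu|^2+h'\sigma)-a\,\partial_tu\cdot\nabla_{\nabla\phi}u\right)dv,\label{local}\\
\int_M\langle S,\nabla X\rangle\,dv&=\int_Ma\,\partial_tu\cdot\nabla_Xu\,dv.\label{stress}
\end{align}
In particular, if $\mu_0^\eps(M)\leq\Lambda$, then
\begin{equation}\label{energy}
\mu_t^\eps(M)+\int_0^t\!\!\int_M(a|\partial_tu|^2+h'\sigma)\,dv\,dt\leq\Lambda,\qquad\text{where }h'=\frac h\eps\geq\frac1{\eps^{2}}.
\end{equation}
\end{lem}

\begin{proof}
We have $\partial_tF=a(\nabla u\cdot\nabla\partial_tu-\eps^{-2}p\cdot\partial_tu)-h'\sigma$, and the same formula without the last term holds for $\nabla_XF$. Multiply \eqref{flow} by $\phi\,\partial_tu$ and by $\nabla_Xu$, which are orthogonal to $u$, and integrate by parts.
\end{proof}

Put $b=2\,\partial_e\log a$, so that $0\leq b\leq(q-2)/e$. Then \eqref{flow} reads
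\begin{equation}\label{flow2}
\partial_tu=\Delta u+\frac b2\nabla_{\nabla e}u+|\nabla u|^2u+\eps^{-2}\big(p-(p\cdot u)u\big).
\end{equation}

\begin{lem}\label{Bochner}
Let $\mathcal A=g+b\gamma$, so that $g\leq\mathcal A\leq qg$. There is $l=l(n)\geq q$ such that $W=e^l$ satisfies
\[\partial_tW-\dv(\mathcal A\nabla W)+le^{l-1}|\nabla^2u|^2\leq C(\eps,M)\,eW.\]
\end{lem}

\begin{proof}
Let $\mathcal L=\partial_t-\Delta-\frac b2\nabla_{\nabla e}$. From \eqref{flow2}, the Ricci identity and $|u-p|^2=2-2p\cdot u$ we get
\begin{align*}
\mathcal L|\nabla u|^2&=-2|\nabla^2u|^2+\langle\gamma,\nabla(b\nabla e)\rangle-2\langle\mathrm{Ric},\gamma\rangle+2|\nabla u|^4-2\eps^{-2}(p\cdot u)|\nabla u|^2,\\
\mathcal L|u-p|^2&=-2(p\cdot u)|\nabla u|^2-2\eps^{-2}(1-(p\cdot u)^2).
\end{align*}
Here $\langle\gamma,\nabla(b\nabla e)\rangle=\dv(b\gamma\nabla e)-b\langle\dv\gamma,\nabla e\rangle$, and the last term is bounded by $C(n)e^{-1/2}|\nabla^2u||\nabla e|$. Since $e\geq\eps^2$, Young's inequality gives
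\[\partial_te-\dv(\mathcal A\nabla e)+|\nabla^2u|^2\leq C_1(n)\frac{|\nabla e|^2}e+C(\eps,M)e^2.\]
The claim follows for $l\geq C_1+1$.
\end{proof}

The second derivatives will be bounded by means of a Liouville theorem. Let $P_R=B_R\times(-R^2,0]$.

\begin{lem}\label{Liouville}
Let $F_0(\xi)$ and $a_0(\xi)$ be obtained from $F$ and $a$ by putting $e=c+|\xi|^2$, with constants $c,\delta>0$. Let $v:\R^n\times(-\infty,0]\to\R^{k+1}$ be a smooth solution of
\[a_0(\nabla v)\partial_tv=\dv(a_0(\nabla v)\nabla v)\]
with $|\nabla v|\leq K$. Then $\nabla v$ is constant.
\end{lem}

\begin{proof}
The constants below depend on $n$, $c$, $\delta$ and $K$. The rescaled maps $v_R=R^{-1}v(Rx,R^2t)$ satisfy the same hypotheses. Let $E(R)$ be the mean value of $|\nabla v-(\nabla v)_{P_R}|^2$ over $P_R$.

\medskip\noindent{\bf Step 1.} A Caccioppoli inequality.

For $|\xi|\leq K$ put $Y=DF_0(\nabla v)-DF_0(\xi)$ and $B=F_0(\nabla v)-F_0(\xi)-DF_0(\xi)(\nabla v-\xi)$. Then $0\leq B\leq C|\nabla v-\xi|^2$, $|Y|\leq C|\nabla v-\xi|$, and
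\[\dv Y=a_0\partial_tv,\qquad\partial_tB=\dv(Y\cdot\partial_tv)-a_0|\partial_tv|^2.\]
Let $\phi$ be a cut-off function. We test the second equation with $\phi^2$ and the first with $\dv(\phi^2(\nabla v-\xi))$. Since $F_0$ is uniformly convex, we obtain
\begin{equation}\label{Cacc}
\int_{P_{R/2}}(|\partial_tv|^2+|\nabla^2v|^2)\leq\frac C{R^2}\int_{P_R}|\nabla v-\xi|^2.
\end{equation}

\medskip\noindent{\bf Step 2.} There are $\vartheta\in(0,\frac14)$ and $E_0>0$ such that $E(R)<E_0$ implies $E(\vartheta R)\leq E(R)$.

Suppose that this fails, with $R=1$, for solutions $v_j$ with $E_j=E_j(1)\to0$. We may assume that $\xi_j=(\nabla v_j)_{P_1}\to\xi$. By \eqref{Cacc}, for suitable constants $c_j$, the maps $z_j=E_j^{-1/2}(v_j-\xi_jx-c_j)$ are bounded in $W^{2,1}_2(P_{1/2})$. Along a subsequence they converge weakly to a map $z$, and $\nabla z_j\to\nabla z$ in $L^2(P_{1/2})$. The limit solves the system $a_0(\xi)\partial_tz=\dv(D^2F_0(\xi)\nabla z)$, which has constant coefficients. Hence $\lim E_j(\vartheta)/E_j\leq C\vartheta^2$, a contradiction if $\vartheta$ is small.

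\medskip\noindent{\bf Step 3.} $E(R)\to0$ as $R\to\infty$.

The computation of Lemma \ref{Bochner}, now without lower order terms, shows that $W=(c+|\nabla v|^2)^l$ satisfies
\begin{equation}\label{sub}
\partial_tW-\dv(\mathcal A\nabla W)+lc^{l-1}|\nabla^2v|^2\leq0.
\end{equation}
Let $W^*=\sup W$, and let $W_R$, $\mathcal A_R$ correspond to $v_R$. Fix a point $z_0$ and a compact set $Q\subset\R^n\times(-\infty,0)$. The weak Harnack inequality for nonnegative supersolutions \cite[Chapter VI]{Li} gives $\int_Q(W^*-W_R)\leq C_Q(W^*-W(z_0))$ for all large $R$. As $z_0$ is arbitrary, $W_R\to W^*$ in $L^1_{loc}$.

By \eqref{Cacc}, $\nabla W_R\rightharpoonup0$ in $L^2_{loc}$, while $\nabla v_R$ and $\mathcal A_R$ are precompact in $L^2_{loc}$. Testing \eqref{sub} with a cut-off function, we find that $\nabla^2v_R\to0$ in $L^2_{loc}(\{t<0\})$. By the equation, the same is true of $\partial_tv_R$. So every limit of $\nabla v_R$ is constant, which proves the claim.

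\medskip
By Steps 2 and 3, $E(r)\leq\vartheta^{-n-2}E(R)\to0$ for each fixed $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Regard \eqref{flow2} as a system for maps into $\R^{k+1}$. Its principal coefficients $g^{ij}\delta^{\alpha\beta}+b\nabla^iu^\alpha\nabla^ju^\beta$ are smooth and satisfy the Legendre condition. Hence it has a unique smooth solution on a maximal interval $[0,t_*)$. The function $y=|u|^2-1$ solves $\mathcal Ly=2(|\nabla u|^2-\eps^{-2}p\cdot u)y$, so $|u|=1$. Assume that $t_*<\infty$. In this proof the constants may depend on $\eps$, $t_*$ and $u_0$.

By \eqref{energy}, $\int_Me^{q/2}dv\leq C$ on $[0,t_*)$. Suppose that $K^2=\max_{M\times[0,t_0]}e$ is large and is attained at $(x_0,t_0)$, with $t_0\geq t_*/2$. On $P=B_{1/K}(x_0)\times(t_0-K^{-2},t_0]$ we have $\partial_tW-\dv(\mathcal A\nabla W)\leq CK^2W$. Moser's estimate for subsolutions gives
\[K^{2l}\leq CK^{n+2}\int_Pe^l\leq CK^{n+2+2l-q}\int_Pe^{q/2}\leq CK^{2l-1}.\]
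Therefore $\nabla u$ is bounded on $M\times[0,t_*)$.

If $\nabla^2u$ is unbounded, choose $(x_i,t_i)$ with $K_i=|\nabla^2u|(x_i,t_i)=\max_{M\times[0,t_i]}|\nabla^2u|\to\infty$. In normal coordinates at $x_i$ put
\[v_i(x,t)=K_i\big(u(x/K_i,t_i+t/K_i^2)-u(0,t_i)\big).\]
Then $\nabla v_i$, $\nabla^2v_i$ and $\partial_tv_i$ are locally uniformly bounded, so the maps $\nabla v_i$ are locally uniformly H\"older continuous in space and time. By the Schauder estimates for parabolic systems, a subsequence converges smoothly to a map $v$ as in Lemma \ref{Liouville}, with $c\geq\eps^2$, $\delta=\delta(t_*)$ and $|\nabla^2v(0,0)|=1$. This is impossible.

Thus $\nabla^2u$ and $\partial_tu$ are bounded. The Schauder estimates then bound all derivatives of $u$, and $u$ extends beyond $t_*$, a contradiction.
\end{proof}

\section{Monotonicity and concentration of the energy}

In this section, $u$ is a smooth solution of \eqref{flow} with $\mu_0^\eps(M)\leq\Lambda$, and $\mu^\eps=F\,dv\,dt$. Let $d$ be the distance of $M$. Fix a smooth function $D$ on $M\times M$ with $D=d^2$ near the diagonal and $cd^2\leq D\leq d^2$. For $z=(y,s)$ and $0<\tau\leq s$ we define
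\[G_y(x,\tau)=\tau^{-m/2}\exp\Big(-\frac{D(x,y)}{4\tau}\Big),\qquad\Phi^\eps_z(\tau)=\int_MG_y(\cdot,\tau)\,d\mu^\eps_{s-\tau}.\]
Note that
\begin{equation}\label{ball}
r^{-m}\mu_t^\eps(B_r(x))\leq2\,\Phi^\eps_{(x,t+r^2)}(r^2).
\end{equation}
We begin with a version of Struwe's monotonicity formula \cite{St} (compare \cite{JS}).

\begin{lem}\label{mono}
There is $\tau_M\in(0,1]$ such that for $0<\tau_1<\tau_2\leq\min\{\tau_M,s\}$,
\begin{equation}\label{monoeq}
\Phi_z^\eps(\tau_1)\leq2\Phi_z^\eps(\tau_2)+C\Lambda\tau_2+n\int_{(\tau_1,\tau_2)\cap(0,n\eps^2)}\int_MG_y(\cdot,\tau)\,\sigma(\cdot,s-\tau)\,dv\,\frac{d\tau}\tau.
\end{equation}
\end{lem}

\begin{proof}
Let $\tau=s-t$ and $\phi=G_y(\cdot,\tau)$. We combine \eqref{local} with \eqref{stress} for $X=\nabla\phi$. Since both identities contain the same weight $a$, we can complete the square:
\begin{align*}
\frac d{dt}\int_M\phi F\,dv=\int_M\Big(&(\partial_t\phi+\Delta\phi)F-\phi a\langle\gamma,\nabla^2\log\phi\rangle-\phi h'\sigma\\
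&-\phi a\left|\partial_tu+\nabla_{\nabla\log\phi}u\right|^2\Big)dv.
\end{align*}
We have $|\nabla^2D-2g|\leq CD$, and $|\nabla D|^2=4D$ near the diagonal. Also $\tau^{-2}\phi\leq C$ where $D\geq\sqrt\tau$. Hence, for small $\tau$,
\[\Big|\partial_t\phi+\Delta\phi+\frac k{2\tau}\phi\Big|+\phi\Big|\nabla^2\log\phi+\frac g{2\tau}\Big|\leq C(\tau^{-1/2}\phi+1).\]
By \eqref{alg} we obtain
\[\frac d{dt}\int_M\phi F\,dv\leq\frac C{\sqrt\tau}\int_M\phi F\,dv+C\Lambda+\int_M\Big(\frac{m+1}{2\tau}-h'\Big)\phi\sigma\,dv.\]
The last term is nonpositive for $\tau\geq n\eps^2$. Gronwall's inequality gives \eqref{monoeq}, provided that $\exp(2C\sqrt{\tau_M})\leq2$.
\end{proof}

We now control the last term of \eqref{monoeq} outside a set of small energy. By \eqref{energy}, the measure $\nu=h\sigma\,dv\,dt$ on $M\times[0,\infty)$ has total mass at most $\eps\Lambda$. For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$, and set
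\[R(z)=\sup\{r\geq0:\nu(Q_r(z))\geq\sqrt\eps\,r^{m+2}\},\qquad\mathcal B^\eps=\{z:R(z)>\delta(t)^2\}.\]
Clearly $R(z)^{m+2}\leq\Lambda\sqrt\eps$.

\begin{lem}\label{stop}
{\rm(i)} Let $z=(x,t)$, $\rho\geq\max\{R(z),\delta(t)^2\}$, $s\in[t,t+2\rho^2]$ and $\rho^2<\tau_2\leq\min\{\tau_M,s\}$. Then
\[\Phi^\eps_{(x,s)}(\rho^2)\leq2\Phi^\eps_{(x,s)}(\tau_2)+C(\Lambda\tau_2+\sqrt\eps).\]

{\rm(ii)} For each $t_1>0$ and all small $\eps$, we have $\mu^\eps(\mathcal B^\eps\cap\{t\geq t_1\})\leq C(t_1,\Lambda)\sqrt\eps$.
\end{lem}

\begin{proof}
(i) We estimate the last term of \eqref{monoeq} with $\tau_1=\rho^2$, and may assume that $\rho^2<n\eps^2$. All times which occur there are within $2n\eps^2$ of $t$, so $h\geq h(t)/C$ at these times. For $r\geq\rho$, the contribution of $\tau\in(r^2,4r^2)$ is therefore at most
\[\frac C{h(t)\,r^{m+2}}\sum_{j\geq2}\exp(-c4^j)\,\nu(Q_{2^jr}(z))\leq\frac{C\sqrt\eps}{h(t)},\]
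because $2^jr>R(z)$. Since $\rho\geq\exp(-2h(t))$, there are at most $Ch(t)$ dyadic values of $r$ to consider. This proves (i).

(ii) Let $z=(x,t)\in\mathcal B^\eps$ with $t\geq t_1$. We apply (i) with $\rho=5R(z)$ and $\tau_2=\min\{\tau_M,t_1\}$. By \eqref{ball}, $\mu^\eps_{t'}(B_\rho(x))\leq C(t_1,\Lambda)\rho^m$ whenever $|t'-t|<\rho^2$. Hence
\[\mu^\eps(Q_{5R(z)}(z))\leq CR(z)^{m+2}\leq C\eps^{-1/2}\nu(Q_{R(z)}(z)).\]
The claim follows from Vitali's covering lemma in the parabolic metric.
\end{proof}

The next lemma says that the whole energy is controlled by the energy of the points at which the scaled energy is large at some small scale. Put
\[\MM(x,t)=\sup_{0<r\leq\sqrt\eps}r^{-m}\int_{B_r(x)}e^{k/2}(\cdot,t)\,dv.\]
We use the conservation laws of the sphere together with a BMO estimate, as in Evans \cite{Ev} and Toro-Wang \cite{TW}. The estimate is the commutator theorem of Coifman, Rochberg and Weiss \cite{CRW}. For the Hodge projection $\Pi$ onto exact $1$-forms on $\R^n$, and $1<s<\infty$, it states that
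\begin{equation}\label{comm}
\|w\,\Pi\alpha-\Pi(w\alpha)\|_{L^s}\leq C(n,s)\,[w]_{BMO}\|\alpha\|_{L^s}.
\end{equation}

\begin{lem}\label{key}
There is $\eta=\eta(n,k)>0$ such that, for all small $\eps$, at every time and for every nonnegative $\phi\in C^1(M)$,
\[\int_M\phi F\,dv\leq C\int_{\{\MM>\eta\}}\phi F\,dv+C\eps\|\phi\|_{C^1}\int_M(1+F+a|\partial_tu|^2)\,dv.\]
\end{lem}

\begin{proof}
Let $L\geq1$ be a constant to be chosen, and put
\[\beta=L^{-2},\qquad\eta=\beta^k,\qquad\rho=L\eps,\qquad v=u-p,\qquad Z=\{\MM\leq\eta\}.\]
The set $Z$ is closed, and $|v|\leq\eps\sqrt e$. We take $\eps$ so small that $100\rho<\sqrt\eps$ and that, in normal coordinates on every ball of radius $100\rho$, the metric is Euclidean up to a factor $2$. We claim that for balls with any centre $x_0$,
\begin{equation}\label{claim}
\int_{B_\rho}F\leq\frac CL\int_{B_{3\rho}}F+C\int_{B_{3\rho}\setminus Z}F+C\int_{B_{3\rho}}(\eps^2+\rho^2a|\partial_tu|^2),
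\end{equation}
where $C$ depends only on $n$ and $k$. To deduce the lemma, multiply \eqref{claim} by $\rho^{-n}\phi(x_0)$ and integrate over $x_0\in M$. After applying Fubini's theorem, replace $\phi(x_0)$ by $\phi(x)$, at the cost of $3\rho\|\phi\|_{C^1}$. For $L=L(n,k)$ large, the first term on the right can then be absorbed.

We prove \eqref{claim} in normal coordinates at $x_0$. We may assume that $Z'=Z\cap\overline B_{2\rho}$ is not empty, since otherwise \eqref{claim} is trivial. Choose cut-off functions $\zeta\in C_c^\infty(B_{2\rho})$ and $\xi\in C_c^\infty(B_{3\rho})$, with $\zeta=1$ on $B_\rho$, $\xi=1$ on $B_{2\rho}$, and gradients bounded by $C/\rho$.

\medskip\noindent{\bf Step 1.} A modification of $v$ outside $Z$.

For $x\in B_{3\rho}$ let $r_x$ be the Euclidean distance from $x$ to $Z'$, and let $\bar v(x)$ be the mean value of $v$ over the Euclidean ball $B_{r_x}(x)$, with $\bar v=v$ on $Z'$. If $r_x\leq r\leq12\rho$, then $B_r(x)$ lies in a geodesic ball of radius $4r$ centred in $Z$. Hence $\int_{B_r(x)}e^{k/2}\leq C\eta r^m$, and Poincar\'e's inequality gives
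\begin{equation}\label{osc}
r^{-n}\int_{B_r(x)}|v-v_{B_r(x)}|^k\leq C\beta^k.
\end{equation}
In the same way, $|v|\leq\rho\sqrt e$ gives $\rho^{-n}\int_{B_{8\rho}}|v|^k\leq C\beta^k$.

Consider a ball $B_r(x)\subset B_{3\rho}$ and a point $y\in B_r(x)$. If $r\leq r_x/2$, then $B_{r_y}(y)\subset B_{2r_x}(x)$ and $r_y\geq r_x/2$. So $|\bar v(y)-v_{B_{2r_x}(x)}|\leq C\beta$ by \eqref{osc}. If $r>r_x/2$, then $B_{r_y}(y)\subset B_{4r}(x)$. So $|\bar v(y)-v_{B_{4r}(x)}|$ is bounded by the maximal function of $(v-v_{B_{4r}(x)})\mathbf 1_{B_{4r}(x)}$, which is controlled in $L^k$ by \eqref{osc}. In both cases the mean oscillation of $\bar v$ on $B_r(x)$ is at most $C\beta$.

The maximal theorem also gives $\rho^{-n}\int_{B_{3\rho}}|\bar v|^k\leq C\beta^k$. By the John-Nirenberg inequality,
\begin{equation}\label{JN}
\|\bar v\|_{L^s(B_{3\rho})}\leq C(s)\beta\rho^{n/s}\qquad\text{for all }s<\infty.
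\end{equation}
Set $w=\zeta\bar v$. On a ball of radius $r\leq\rho/2$, the cut-off adds at most $C\rho^{-1}\|\bar v\|_{L^n(B_{3\rho})}$ to the mean oscillation. On larger balls the mean value of $|w|$ is at most $C\beta$. Therefore $[w]_{BMO(\R^n)}\leq C\beta$.

\medskip\noindent{\bf Step 2.} The critical term.

For components $i,j\in\{1,\dots,k+1\}$ let $\Omega^{ij}=a(u^i\,du^j-u^j\,du^i)$. From $|u|=1$ and \eqref{flow} we get
\begin{equation}\label{cons}
a|\nabla u|^2u^i=\sum_j\langle\Omega^{ij},du^j\rangle,\qquad|\dv\Omega^{ij}|\leq Ca\Big(|\partial_tu|+\frac{|v|}{\eps^2}\Big).
\end{equation}
Put $\tilde v=\xi v$, so that $|\nabla\tilde v|\leq C\sqrt e$. On $\R^n$ we decompose
\[w^idu^j=w^id\tilde v^j=d\psi^{ij}+\chi^{ij},\qquad\psi^{ij}=\Delta^{-1}\dv(w^i\nabla\tilde v^j).\]
Then $\chi^{ij}=w^i\Pi d\tilde v^j-\Pi(w^id\tilde v^j)$. Let $s\in\{k,q\}$, and note that $\frac1s+\frac1n<1$. By \eqref{comm}, the Hardy-Littlewood-Sobolev inequality, the Sobolev inequality and \eqref{JN},
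\begin{gather*}
\|\chi\|_{L^s}\leq C\beta\|\nabla\tilde v\|_{L^s},\qquad\|\psi\|_{L^s}\leq C\|w\|_{L^n}\|\nabla\tilde v\|_{L^s}\leq C\beta\rho\|\nabla\tilde v\|_{L^s},\\
\||\bar v||\tilde v|\|_{L^s}\leq\|\bar v\|_{L^{ns}(B_{3\rho})}\|\tilde v\|_{L^{ns/(n-1)}}\leq C\beta\rho\|\nabla\tilde v\|_{L^s}.
\end{gather*}
Let $N=|\chi|+\rho^{-1}(|\psi|+|\bar v||\tilde v|)$. Applying H\"older's inequality to each of the two terms of $a$, we obtain
\begin{equation}\label{N}
\int_{B_{3\rho}}aN^2\leq C\beta^2\int_{B_{3\rho}}F.
\end{equation}
Since $\xi=1$ on the support of $w$, we have $w^idu^j=d(\xi\psi^{ij})-\psi^{ij}d\xi+\xi\chi^{ij}$. Integrating by parts and using \eqref{cons} and \eqref{N}, we find
\begin{align}\label{crit}
\Big|\int a|\nabla u|^2u\cdot w\Big|&\leq C\int_{B_{3\rho}}aN\big(L\sqrt e+\rho|\partial_tu|\big)\\
&\leq\frac CL\int_{B_{3\rho}}F+\rho^2\int_{B_{3\rho}}a|\partial_tu|^2.\nonumber
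\end{align}

\medskip\noindent{\bf Step 3.} Proof of \eqref{claim}.

Multiply \eqref{flow} by $\zeta v$. Since $(p-(p\cdot u)u)\cdot v=-|v|^2+\frac14|v|^4$, we get
\[\int\zeta a(e-\eps^2)=\int\zeta a|\nabla u|^2u\cdot v+\int\zeta a\frac{|v|^4}{4\eps^2}-\int a\,v\cdot(\nabla_{\nabla\zeta}u+\zeta\partial_tu).\]
In the first integral on the right we replace $\zeta v$ by $w$ and use \eqref{crit}. The error is at most $C\int_{B_{2\rho}\setminus Z}F$, because $|v|,|\bar v|\leq2$. The second integrand is at most $L^2aN^2$ on $Z'$, and at most $CF$ elsewhere. The third integrand is bounded by $CL^{-1}F+\rho^2a|\partial_tu|^2$, because $|v|\leq L^{-1}\rho\sqrt e$. Finally, $F\leq2a(e-\eps^2)+C\eps^2$. Together with \eqref{N}, these estimates give \eqref{claim}.
\end{proof}

\section{Convergence to a Brakke flow}

Let $u^\eps$ be as in Theorem \ref{T2}. By \eqref{local} and Young's inequality, for $\psi\in C^1(M)$ the function
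\begin{equation}\label{semi}
t\mapsto\int_M\psi^2d\mu^\eps_t-q\Lambda\|\nabla\psi\|_{L^\infty}^2t\quad\text{is nonincreasing.}
\end{equation}
By Helly's theorem and a diagonal argument, we may assume that $\mu_t^\eps\rightharpoonup\mu_t$ for every $t\geq0$. Then $\mu^\eps\rightharpoonup\mu=\mu_t\,dt$. We may also assume that $(a|\partial_tu^\eps|^2+h'\sigma)\,dv\,dt$ converges weakly to a measure $\mathcal D$, of total mass at most $\Lambda$.

Define $\Phi_z$ from $\mu_t$ as in Section 3. For fixed $\tau_1$, the last term of \eqref{monoeq} vanishes when $\eps$ is small. By \eqref{ball}, it follows that
\begin{equation}\label{upper}
\mu_t(B_r(x))\leq C(t_1,\Lambda)\,r^m\qquad\text{for all }x\in M,\ r>0,\ t\geq t_1>0.
\end{equation}

\begin{lem}[Clearing-out]\label{clear}
Let $\eta_1=\eta/(8k)$. There is $\tau_*=\tau_*(M,k,\Lambda)>0$ such that $\Phi_z(\tau)\geq\eta_1$ whenever $z=(y,s)\in\spt\mu$ and $0<\tau\leq\min\{\tau_*,s\}$.
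\end{lem}

\begin{proof}
Let $\tau_*\leq\tau_M/2$. Suppose that $\Phi_z(\tau)<\eta_1$, and put $t_0=s-\tau$. Since $\mu^\eps_{t_0}\rightharpoonup\mu_{t_0}$, there is a neighbourhood $U\subset\{|t-s|<\tau/2\}$ of $z$ such that $\Phi^\eps_{(x,t)}(t-t_0)<\eta_1$ for all $(x,t)\in U$ and all small $\eps$. Let $U'\Subset U$ be a smaller neighbourhood, and let $(x,t)\in U'\setminus\mathcal B^\eps$.

If $\delta(t)^2\leq r\leq\sqrt\eps$, then \eqref{ball} and Lemma \ref{stop}(i), with $\tau_2=t+r^2-t_0$, give
\[r^{-m}\int_{B_r(x)}e^{k/2}dv\leq2k\big(2\eta_1+C(\Lambda\tau_*+\sqrt\eps)\big)\leq\eta,\]
provided that $\tau_*$ and $\eps$ are small. If $r<\delta(t)^2$, then H\"older's inequality and $q=n+1$ give
\[r^{-m}\int_{B_r(x)}e^{k/2}dv\leq C\Big(r\int_Me^{q/2}dv\Big)^{k/q}\leq C(\Lambda\delta(t))^{k/q}\leq\eta\]
for small $\eps$. Thus $U'\cap\{\MM>\eta\}\subset\mathcal B^\eps$.

Now integrate the inequality of Lemma \ref{key} over a short time interval around $s$, with $\phi$ a cut-off function near $y$. By Lemma \ref{stop}(ii) and \eqref{energy}, the right-hand side tends to zero. Hence $\mu$ vanishes near $z$, a contradiction.
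\end{proof}

As in \cite{LW} and \cite{BOS}, the dissipation measure lets us pass from Gaussian densities to densities at a fixed time.

\begin{lem}\label{density}
For every $t>0$ we have $\HH^m(\spt\mu_t)<\infty$. For $\mu$-a.e.\ $(x,t)$,
\[\limsup_{r\to0}r^{-m}\mu_t(B_r(x))\geq c(m)\eta_1.\]
\end{lem}

\begin{proof}
Let $z=(x,t)\in\spt\mu$ with $t>0$. Let $\phi_r$ be the product of $\exp(-d(\cdot,x)^2/4r^2)$ with a standard cut-off function which is supported in $B_{2Lr}(x)$ and equals one on $B_{Lr}(x)$. By Lemma \ref{clear} and \eqref{upper}, there is $L\geq1$, independent of $x$, such that
\begin{equation}\label{back}
\int_M\phi_r\,d\mu_{t-r^2}\geq\tfrac12\eta_1r^m\qquad\text{for all small }r.
\end{equation}
So at most $2\Lambda\eta_1^{-1}r^{-m}$ of the balls $B_{2Lr}(x)$ can be disjoint, and $\{x:(x,t)\in\spt\mu\}$ has finite $\HH^m$-measure. By \eqref{semi}, this set contains $\spt\mu_t$.

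For $\lambda,t_1>0$, consider the points $z\in\{t\geq t_1\}$ with $\limsup_{r\to0}r^{-m}\mathcal D(Q_r(z))>\lambda$. By Vitali's lemma they are covered by cylinders $Q_{5r_i}$ with arbitrarily small radii and $\sum r_i^m\leq\Lambda/\lambda$. Since $\mu(Q_{5r_i})\leq Cr_i^{m+2}$ by \eqref{upper}, they form a $\mu$-null set. Thus $\mathcal D(Q_r(z))=o(r^m)$ for $\mu$-a.e.\ $z$.

At such a point, \eqref{local} and the Cauchy-Schwarz inequality give, with $Q=Q_{3Lr}(z)$,
\[\int_M\phi_r\,d\mu_{t-r^2}-\int_M\phi_r\,d\mu_t\leq\mathcal D(Q)+\frac Cr\mathcal D(Q)^{1/2}\mu(Q)^{1/2}=o(r^m).\]
By \eqref{back}, $\liminf_{r\to0}r^{-m}\int\phi_r\,d\mu_t\geq\eta_1/2$. Writing the Gaussian as a superposition of characteristic functions of balls, we obtain the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
With the density bound at hand, we follow the approach of Ambrosio and Soner \cite{AS}. We have $|S|\leq CF$, and $\iint\sigma\leq\eps^2\Lambda$ by \eqref{energy}. By \eqref{alg}, along a subsequence,
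\[S\,dv\,dt\rightharpoonup A\mu,\qquad A\leq g,\qquad\tr A\geq m,\]
where $A$ is a bounded symmetric tensor. For continuous vector fields $X(x,t)$ we have
\[\Big|\int_{t_1}^{t_2}\!\!\int_Ma\,\partial_tu^\eps\cdot\nabla_Xu^\eps\,dv\,dt\Big|^2\leq q\Lambda\int_{t_1}^{t_2}\!\!\int_M|X|^2d\mu_t^\eps\,dt.\]
Hence we may assume that $-a\,\partial_tu^\eps\cdot\nabla u^\eps\,dv\,dt\rightharpoonup H\mu$ with $H\in L^2(\mu)$. None of these measures concentrates on a time slice, so the convergence holds on each $M\times[t_1,t_2]$. From \eqref{stress}, for a.e.\ $t$,
\begin{equation}\label{first}
\int_M\langle A,\nabla X\rangle\,d\mu_t=-\int_MH\cdot X\,d\mu_t\qquad\text{for all }X\in C^1.
\end{equation}

Fix such a time $t>0$ at which $H\in L^2(\mu_t)$ and the bound of Lemma \ref{density} holds $\mu_t$-a.e. Let $x$ satisfy this bound and be a Lebesgue point of $A$ and $H$ for $\mu_t$. Along some sequence $r_j\to0$, the dilations of $r_j^{-m}\mu_t$ about $x$ converge to a measure $\lambda\neq0$ on $T_xM$, and $\lambda(B_R)\leq CR^m$ by \eqref{upper}. By \eqref{first}, $A(x)\nabla\lambda=0$ in the sense of distributions. So $\lambda$ is invariant under translations in the range of $A(x)$, and its growth forces $\operatorname{rank}A(x)\leq m$. Since $A\leq g$ and $\tr A\geq m$, the tensor $A(x)$ is the orthogonal projection onto an $m$-plane.

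Thus $\mu_t$ and $A$ define an $m$-varifold with bounded first variation and with positive upper density almost everywhere. By Allard's theorem \cite[5.5]{Al}, such a varifold is rectifiable. Its mean curvature is $H$ by \eqref{first}, and the lower bound for $\theta_t$ follows from Lemma \ref{density}.

It remains to prove \eqref{Brakke}. Pointwise,
\[a|\partial_tu^\eps|^2\geq-2a\,\partial_tu^\eps\cdot\nabla_Xu^\eps-(Fg-S)(X,X).\]
Therefore, for $\phi\geq0$,
\[\liminf_{\eps\to0}\int_{t_1}^{t_2}\!\!\int_M\phi a|\partial_tu^\eps|^2dv\,dt\geq\int_{t_1}^{t_2}\!\!\int_M\phi\left(2H\cdot X-|X-AX|^2\right)d\mu_t\,dt.\]
This holds for continuous $X$, and by density for all $X\in L^2(\mu)$. Taking for $X$ large multiples of $AH$, we see that $AH=0$; that is, $H$ is normal. Taking $X=H$ and passing to the limit in \eqref{local}, we obtain \eqref{Brakke}.
\end{proof}

\section{Motion of cycles in homotopy classes}

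In this section $M$ is oriented. For a Lipschitz map $f:M\to S^k$ and a.e.\ $y$, we denote by $Z_y(f)$ the integral cycle given by the oriented level set $f^{-1}(y)$. We refer to \cite{Fe} for the coarea formula and the basic theorems on currents.

\begin{lem}\label{integral}
If $\mu_t^\eps(M)\leq\Lambda$, then there is an integral cycle $Z$ with $\Mass(Z)\leq C\Lambda$ and $\Flat(J_t^\eps-Z)\leq C\Lambda\eps$.
\end{lem}

\begin{proof}
Let $u=u^\eps(t)$. Since $|u-p|\leq\eps\sqrt e$,
\begin{equation}\label{small}
\int_M|u-p||\nabla u|^{k-1}dv\leq k\Lambda\eps.
\end{equation}
Identify a small cap $B$ around $-p$ with a ball in $\R^k$, and let $\omega_1\geq0$ be a smooth $k$-form of integral one supported in $B$. Then $\omega-\omega_1=d\alpha_1$, and after subtracting an exact form we may assume that $\alpha_1(p)=0$. By \eqref{small}, $\|u^*\alpha_1\|_{L^1}\leq C\Lambda\eps$. So $J_t^\eps$ is within flat distance $C\Lambda\eps$ of the current defined by $u^*\omega_1$, which equals $\int Z_{y'}(u)\,\omega_1(y')$.

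For a.e.\ $y,y'\in B$, the cycle $Z_y(u)-Z_{y'}(u)$ bounds the preimage of the segment $[y',y]$. For fixed $y-y'$, apply the coarea formula to the composition of $u$ with the projection along $y-y'$. This gives
\[\int_B\int_B\Flat(Z_y(u)-Z_{y'}(u))\,dy\,dy'\leq C\int_{u^{-1}(B)}|\nabla u|^{k-1}dv\leq C\Lambda\eps.\]
Also $\int_B\Mass(Z_y(u))\,dy\leq C\Lambda$. By Chebyshev's inequality, we can take $Z=Z_y(u)$ for a suitable $y$.
\end{proof}

The next lemma uses a retraction onto a skeleton, in the manner of White \cite{Wh} and of Almgren, Browder, Caldini and De Lellis \cite{ABCD}.

\begin{lem}\label{framed}
Let $f$ and $T$ be as in Theorem \ref{T3}{\rm(ii)}. There are smooth maps $f_j$ homotopic to $f$, with regular values $y_j$, such that $Z_j=Z_{y_j}(f_j)$ satisfies $\Flat(Z_j-T)\to0$ and $\limsup\Mass(Z_j)\leq\Mass(T)$.
\end{lem}

\begin{proof}
Every integral cycle is a flat limit, with convergence of the masses, of homologous integral cycles each of which is simplicial for some smooth triangulation of $M$ (see \cite{ABCD}, and \cite[4.2.20--21]{Fe} for the Euclidean case). So we may assume that $T=\sum\theta_\Delta[\Delta]$ is simplicial.

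Let $K_0$ be the $(m-1)$-skeleton of the triangulation, and let $K_1$ be the $k$-skeleton of the dual cell decomposition. Each $n$-simplex of the barycentric subdivision is the join of a simplex in $K_0$ and a simplex in $K_1$. So we can write $x=(1-\lambda)x_0+\lambda x_1$ with $x_i\in K_i$ and $\lambda\in[0,1]$. The map $\pi(x)=x_1$ is a deformation retraction of $\{\lambda>0\}$ onto $K_1$.

In the $k$-cell dual to $\Delta$, choose $|\theta_\Delta|$ small disjoint discs near the barycentre of $\Delta$, each inside an open $k$-simplex. Let $\varphi:K_1\to S^k$ be a Lipschitz map which equals $p$ outside the discs, and which maps each open disc diffeomorphically onto $S^k\setminus\{p\}$ with the sign of $\theta_\Delta$. For $y\neq p$, the level set $T_y$ of $\varphi\circ\pi$ consists of $|\theta_\Delta|$ cones over each $\partial\Delta$, with vertices in the discs. Given $\beta>0$, we place the discs so close to the barycentres that
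\[\Mass(T_y)\leq\Mass(T)+\beta,\qquad\Flat(T_y-T)\leq\beta\qquad\text{for all }y\neq p.\]
The maps $\varphi$ and $f|_{K_1}$ define the same class in $H^k(K_1;\mathbb Z)$, so they are homotopic by Hopf's theorem. By homotopy extension, there is a Lipschitz map $\hat f$ homotopic to $f$ with $\hat f=\varphi\circ\pi$ on $\{\lambda\geq\frac12\}$.

For $0<s<\frac12$, let $\Psi_s$ be the bi-Lipschitz homeomorphism of $M$ which keeps $x_0,x_1$ and changes $\lambda$ piecewise linearly, sending $0,\frac12,1$ to $0,s,1$. As $s\to0$, its restriction to $\{\lambda\leq\frac12\}$ converges in $C^1$ on each simplex to a map into $K_0$. So its $m$-dimensional Jacobians tend to zero uniformly there. The map $\hat f_s=\hat f\circ\Psi_s^{-1}$ is homotopic to $f$ and equals $\varphi\circ\pi$ on $\{\lambda\geq s\}$. Hence $\int\Mass(Z_y(\hat f_s)-T_y)\,\omega(y)\to0$.

Fix a small $s$, and approximate $\hat f_s$ by smooth maps $\tilde f$, uniformly and in $W^{1,k}$, with bounded Lipschitz constants. We apply the coarea formula to $\tilde f$ and to the geodesic homotopy between $\tilde f$ and $\hat f_s$. For a close enough approximation, it gives
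\[\int\Mass(Z_y(\tilde f))\,\omega(y)\leq\Mass(T)+2\beta,\qquad\int\Flat(Z_y(\tilde f)-T)\,\omega(y)\leq2\beta.\]
So for some regular value $y$,
\[\Mass(Z_y(\tilde f))+\beta^{-1/2}\Flat(Z_y(\tilde f)-T)\leq\Mass(T)+2\beta+2\sqrt\beta.\]
Letting $\beta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) The form $u^*\omega$ is simple, and the inequality between the arithmetic and geometric means gives $\kappa|u^*\omega|\leq\frac1k|\nabla u|^k\leq F$. So $\kappa\|J_t^\eps\|\leq\mu_t^\eps$. By the homotopy formula and \eqref{energy}, for $s<t$,
\begin{align*}
\Flat(J_t^\eps-J_s^\eps)&\leq C\int_s^t\!\!\int_M|\partial_tu^\eps||\nabla u^\eps|^{k-1}\\
&\leq C\int_s^t\!\!\int_M(a|\partial_tu^\eps|^2)^{1/2}F^{1/2}\leq C\Lambda(t-s)^{1/2}.
\end{align*}
By the Arzel\`a-Ascoli theorem, a subsequence of $J_t^\eps$ converges for every $t$, and both estimates pass to the limit. The limits are integral cycles by Lemma \ref{integral} and the Federer-Fleming compactness theorem.

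(ii) Let $Z=Z_j$ be as in Lemma \ref{framed}, and let $\nu_1,\dots,\nu_k$ be the orthonormalization of the normal frame induced by $f_j$. The inverse stereographic projection from $p$ is conformal, so its $k$-energy is $\kappa$. Cutting it off near infinity, we get a smooth map $V:\R^k\to S^k$ of degree one, equal to $p$ outside a ball, with $\frac1k\int|\nabla V|^k\leq\kappa+1/j$. Define
\[u_0^\eps\Big(\exp_x\sum_iz_i\nu_i(x)\Big)=V(z/\eps^2),\qquad x\in Z,\]
in a tubular neighbourhood of $Z$, and $u_0^\eps=p$ elsewhere. By the Pontryagin construction, $u_0^\eps$ is homotopic to $f_j$.

In a tube of radius $C\eps^2$ we have $e=\eps^{-4}(|\nabla V|^2(z/\eps^2)+o(1))$, and outside it $e=\eps^2$. Also $\delta(0)\eps^{-2q}\to0$. Hence $J_0^\eps\rightharpoonup Z$ and $\limsup\mu_0^\eps(M)\leq(\kappa+1/j)\Mass(Z)$. Letting $j\to\infty$ slowly as $\eps\to0$, we obtain $J_0^\eps\rightharpoonup T$ and $\limsup\mu_0^\eps(M)\leq\kappa\Mass(T)$. Since every limit of $\mu_0^\eps$ dominates $\kappa\|T\|$, it follows that $\mu_0^\eps\rightharpoonup\kappa\|T\|$.

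(iii) We work on a compact subinterval $[0,t_1]$ of $[0,t_*)$, and use the squared distance as a test function (compare \cite{AS}, \cite{JS}). Let $\phi$ be smooth, equal to $\frac12\dist(\cdot,\Sigma_t)^2$ near $\Sigma_t$, and positive elsewhere. Consider a point $\exp_y(r\nu)$, where $\nu$ is a unit normal of $\Sigma_t$ at $y$. There $\partial_t\phi=-rH_{\Sigma_t}\cdot\nu$. By the Jacobi equation, in a parallel frame and up to $O(r^2)$, the Hessian $\nabla^2\phi$ is block diagonal, with tangential block $-r\,\mathrm{II}\cdot\nu$ and normal block the identity. For small $r$, its trace on any $m$-plane is thus at least $-rH_{\Sigma_t}\cdot\nu-Cr^2$. Therefore $\partial_t\phi-\langle A,\nabla^2\phi\rangle\leq C\phi$ on all of $M$. By \eqref{Brakke}, \eqref{first} and Gronwall's inequality, $\int\phi\,d\mu_t=0$. So $\spt\mu_t\subset\Sigma_t$.

By (i) and the constancy theorem, $J_t$ has a constant integer multiplicity on each component of $\Sigma_t$. It is continuous in $t$, so $J_t=[\Sigma_t]$ and $\mu_t\geq\kappa\HH^m\llcorner\Sigma_t$. Testing \eqref{first} with fields normal to $\Sigma_t$ gives $H=H_{\Sigma_t}$. Then \eqref{Brakke} with $\phi=1$ yields
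\[\mu_t(M)\leq\kappa\HH^m(\Sigma_0)-\kappa\int_0^t\!\!\int_{\Sigma_s}|H_{\Sigma_s}|^2d\HH^m\,ds=\kappa\HH^m(\Sigma_t).\]
Hence $\mu_t=\kappa\HH^m\llcorner\Sigma_t$.
\end{proof}

\section{The Ginzburg-Landau functional for $k\geq3$}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $N$ be the integer part of $|\log\eps|^{1/(k-1)}$. We consider maps of the form
\[u(x)=\big(f_1(x_1)\cos Nx_2,\ f_1(x_1)\sin Nx_2,\ f_2(x_1),\ 0,\dots,0\big),\]
with $f_1$ even and $f_2$ odd. These are the fixed points in $W^{1,k}\cap L^{2k}$ of a compact group of symmetries of the $C^1$ functional $I_\eps$. The group is generated by the translations in $x_3,\dots,x_n$, the translations in $x_2$ combined with rotations of $(u^1,u^2)$, the reflections $(x_2,u^2)\mapsto-(x_2,u^2)$ and $(x_1,u^3)\mapsto-(x_1,u^3)$, and the sign changes of $u^4,\dots,u^k$. By the principle of symmetric criticality \cite{Pa}, a minimizer in this class is a critical point of $I_\eps$.

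In this class, $I_\eps$ is a fixed multiple of
\[\int_0^\pi\Big(|f'|^2+N^2f_1^2+\frac{(1-|f|^2)^2}{2\eps^2}\Big)^{k/2}dx_1,\qquad f=(f_1,f_2),\quad f_2(0)=f_2(\pi)=0.\]
A minimizer $f$ exists by the direct method, and we may assume that $f_2\geq0$ on $[0,\pi]$. Compare it with a path on the unit circle which equals $(1,0)$ at the end points and $(0,1)$ on $[\frac1N,\pi-\frac1N]$. This shows that the minimum is at most $CN^{k-1}\leq C|\log\eps|$.

The energy on $[0,\frac1N]$ is at least $cN^{k-1}$. Indeed, if $f_2$ reaches $\frac12$ on this interval, the bound follows from the term $|f'|^k$. Otherwise $f_1^2+\frac12(1-|f|^2)^2\geq c$ there, and it follows from $N\leq1/\eps$. The same holds on $[\pi-\frac1N,\pi]$.

Now fix a small $r>0$. There are points $s_1\in(r/2,r)$ and $s_2\in(\pi-r,\pi-r/2)$ at which the integrand is at most $CN^{k-1}/r$. At these points $f\to(0,1)$ and $\eps^{-2}(1-|f|^2)^2=o(N^2)$. On $[s_1,s_2]$ we compare $f$ with the path which equals $(0,1)$ on $[s_1+\frac1N,s_2-\frac1N]$, and whose modulus and angle are linear on the two remaining intervals. This path has energy $o(N^{k-1})$. By minimality, the energy of $f$ on $[r,\pi-r]$ is $o(N^{k-1})$.

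The energy density of $u$ depends only on $x_1$, and $N^{k-1}/|\log\eps|\to1$. Hence every limit of the normalized energy measures has the stated form. Such a measure is singular with respect to the volume and vanishes on every $m$-rectifiable set.
\end{proof}

\end{document}
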